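# Which differential complexes have conforming finite elements?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generically exact complex of homogeneous constant-coefficient operators has conforming finite element subcomplexes with local bounded commuting projections, on all simplicial meshes, if and only if each symbol has constant rank on $\mathbb C^n\setminus\{0\}$. The construction is explicit. It gives conforming finite elements, with the correct cohomology on domains of any topology, for all constant-coefficient Bernstein–Gelfand–Gelfand (BGG) complexes in all dimensions. We also prove that every $C^r$ polynomial element on $n$-simplices has degree at least $2^nr+1$. Consequently our Hessian complexes have the least possible degree for every $n\ge3$.

## 1. Introduction

### Previous results

The de Rham complex has conforming finite element subcomplexes in every dimension [1], with local bounded commuting projections [2, 3]. The corresponding theory for the BGG complexes [4, 5] has been built case by case.

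- Chen and Huang [6] derived conforming Hessian, elasticity and divdiv complexes on topologically trivial domains in three dimensions, unifying earlier constructions such as [7]. Later three-dimensional work treats the conformal complexes [8, 9] and split meshes, for example [10].
- In arbitrary dimension, conforming BGG complexes are known on tensor-product grids [11]. On simplices, K. Hu and Lin [12] construct form-valued elements with relaxed conformity and leave their cohomology in general dimension open. They note that the existing conforming simplicial constructions are restricted to particular dimensions or slots of a complex.
- J. Hu, Liang and Lin [13] deduce the correct cohomology and bounded projections from the exactness of certain bubble complexes. They verify that hypothesis for examples in dimensions two and three.
- Scalar $C^r$ elements of degree $2^nr+1$ exist in every dimension [14]. This degree is minimal among elements whose global space is a superspline space [15].

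### New results

Throughout, $n\ge2$. A *mesh* $\mathcal T$ is a finite simplicial complex triangulating the closure of an open set $\Omega\subset\mathbb R^n$, where $\overline\Omega$ is a topological manifold with boundary $\partial\Omega$. Lipschitz polyhedra qualify. A *face* is a simplex of any dimension, a *cell* has dimension $n$, and a *facet* has dimension $n-1$. We write $\omega_T$ for the union of the cells meeting a cell $T$.

Consider a complex of homogeneous constant-coefficient operators of positive order,
$$
C^\infty\otimes E^0\xrightarrow{D_0}C^\infty\otimes E^1\xrightarrow{D_1}\cdots\xrightarrow{D_{N-1}}C^\infty\otimes E^N ,\tag{1}
$$
where the $E^i$ are finite-dimensional Euclidean spaces. The symbol $D_i(\zeta)$ is obtained by substituting $\zeta\in\mathbb C^n$ for $\partial$.

We say that (1) *has a finite element calculus* if, for some $p$, every mesh carries the following.

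1. Spaces $V^i$ of $E^i$-valued piecewise polynomials of degree at most $p$, containing the constants, with $D_iV^i\subset V^{i+1}$ in the sense of distributions.
2. Linear projections $\Pi^i:L^2(\Omega;E^i)\to V^i$ such that $D_i\Pi^iu=\Pi^{i+1}D_iu$ whenever $u,D_iu\in L^2$, and
$$\|\Pi^iu\|_{L^2(T)}\le C\|u\|_{L^2(\omega_T)},$$
where $C$ depends on the mesh only through its shape regularity.

**Theorem A.** *Suppose the symbol sequence of (1) is exact at $E^1,\dots,E^{N-1}$ for at least one $\zeta\ne0$. Then (1) has a finite element calculus if and only if every $D_i(\zeta)$ has constant rank on $\mathbb C^n\setminus\{0\}$.*

For a single operator the exactness hypothesis is vacuous. The rank condition has been studied in analysis [16], and it is stronger than its real counterpart. It fails for the Laplace, Cauchy–Riemann, Dirac and curl curl operators. It also fails for the linearized Einstein operator when $n\ge4$, because transverse traceless tensors enlarge the kernel at null vectors $\zeta$. None of these operators has a finite element calculus.

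Existence follows from the explicit **Theorem B**, stated in Section 2, which covers all constant-coefficient BGG complexes. The degrees there generally grow exponentially with $n$. The next theorem shows that this cannot be avoided. It removes the superspline hypothesis from the degree bound of [15].

**Theorem C.** *Suppose every $n$-simplex $T\subset\mathbb R^n$ is assigned a map $I_T:C^\infty(\mathbb R^n)\to\mathbb P_p$, not necessarily linear, such that:*

- *if $u$ is constant near $T$, then $I_Tu$ is that constant;*
- *if $T\cap T'$ is a common facet, then $I_Tu$ and $I_{T'}u$ have the same derivatives of order at most $r$ on it.*

*Then $p\ge2^nr+1$.*

The proofs use the Bernstein lattice decomposition of [14], the gluing viewpoint of finite element systems [17], and a double complex over stars in the spirit of [2].

## 2. The finite element spaces

A *graded complex* consists of spaces $E^i=\bigoplus_{j=0}^dE^i_j$, with $d\geq 1$, and constant-coefficient operators $D_i$ satisfying $D_{i+1}D_i=0$. The block of $D_i$ from $E^i_j$ to $E^{i+1}_k$ is required to be homogeneous of order $k-j$, and zero if $k<j$. We write $E=\bigoplus_iE^i$ and $D=\bigoplus_iD_i$. Such a complex is called:

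- *$\mathbb C$-elliptic* if the symbol sequence $0\to E^0\to\dots\to E^N\to0$ is exact for every $\zeta\in\mathbb C^n\setminus\{0\}$;
- *homogeneous* if each $E^i$ lies in one degree $d_i$, with $d_0<\dots<d_N$;
- *affine* if it is homogeneous, each $E^i$ is a $GL_n$-invariant space of covariant tensors of rank $d_i$, and $D$ commutes with pullback by invertible affine maps.

Fix a $\mathbb C$-elliptic graded complex. The shape functions form the complex
$$\mathcal P^i=\bigoplus_j\mathbb P_{p-j}\otimes E^i_j .$$

### Weights

For a face $F$ of codimension $c\ge1$, assign weights to the components of $E$ by one of two rules.

**(G), for any complex.** The component $E_j$ has weight $j$. Put $m=d-1$ and $t_0=\dots=t_{n-1}=0$.

**(A), for affine complexes.** Choose a basis of covectors, $c$ of which annihilate the tangent space of $F$. The weight of a tensor monomial is the number of its factors among those $c$. Let $t_k$ be the largest number of factors from $k$ prescribed basis covectors in any monomial occurring in $E$. Put $m=t_1-1$.

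Let $E_F^{>s}$ consist of the elements of $E$ all of whose components have weight greater than $s$. This subspace does not depend on the basis. Choose integers with
$$
r_1\ge m,\qquad r_{c+1}\ge2r_c,\qquad p\ge d,\qquad p>r_n+\max_{1\le c\le n}(r_c+t_{n-c}).\tag{2}
$$
Write $r_F=r_c$ when $F$ has codimension $c$. The permitted jumps at $F$ are
$$
J_F=\{u\in\mathcal P:\ \partial^\beta u(x)\in E_F^{>r_F-|\beta|}\text{ for all }x\in F,\ |\beta|\le r_F\}.
$$
Define
$$
V^i=\{u:\ u_T:=u|_T\in\mathcal P^i,\ \ u_T-u_{T'}\in J_F\text{ whenever }F\subset T\cap T',\ T\neq T'\}.
$$

Under (G), the $E_j$ component is simply $C^{r_c-j}$ at faces of codimension $c$. Under (A), $\partial^\beta u(v_1,\dots,v_{d_i})$ is single-valued on $F$ whenever $|\beta|$ plus the number of arguments not tangent to $F$ is at most $r_F$.

For homogeneous complexes we also define $W^i\supset V^i$ by keeping the conditions in codimension at least two and replacing those on facets by $D_iu\in L^2(\Omega)$, with $D_N=0$. Thus $W^i$ has only the natural $H(D_i)$ continuity across facets.

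Let $K^i$ be the cohomology of $\mathbb R[x]\otimes E$ at index $i$. We write $\mathcal D$ for test functions and $\mathcal D'$ for distributions.

**Theorem B.** *Let the complex be $\mathbb C$-elliptic and assume (2). On every mesh the following hold for $V$, and also for $W$ if the complex is homogeneous.*

1. *$V$ is a subcomplex of $\mathcal D'(\Omega)\otimes E$. Each $V^i$ is a finite element space with shape functions $\mathcal P^i$ and unisolvent degrees of freedom attached to the faces.*
2. *The inclusion induces an isomorphism on cohomology, and*
$$H^i(V)\cong\bigoplus_{a+b=i}H^a(\Omega;\mathbb R)\otimes K^b .$$
3. *There are projections $\Pi^i:\mathcal D'(\Omega)\otimes E^i\to V^i$ with $D\Pi=\Pi D$ and*
$$\|\Pi^iu\|_{L^q(T)}\le C\|u\|_{L^q(\omega_T)},\qquad1\le q\le\infty .$$
*The constant depends only on the complex, the parameters and the shape regularity. If $E^i$ has several degrees, both norms weight the $E_j$ component by $(\operatorname{diam}T)^j$.*
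4. *Given a submesh triangulating $\overline{\Omega_0}\subset\overline\Omega$, one can arrange that $(\Pi u)|_{\Omega_0}$ depends only on $u|_{\Omega_0}$.*

Since $\Pi$ fixes $\mathcal P$, part 3 gives approximation of optimal order. Part 4 allows homogeneous essential boundary conditions, imposed by extension by zero to an exterior layer.

### Examples

Every constant-coefficient BGG complex of [4, 5] is $\mathbb C$-elliptic. Indeed, it is a direct summand, through constant-coefficient operators, of a twisted de Rham complex. The symbol of the latter is block triangular with Koszul complexes on the diagonal, so it is exact for complex $\zeta\ne0$. For these complexes $K^b=0$ when $b>0$.

Taking $r_c=2^{c-1}m$ in (2) gives the following ranges.

| Complex | Rule | Admissible $p$ |
|---|---|---|
| Any $\mathbb C$-elliptic graded complex, including the conformal complexes | (G) | $p\ge2^n(d-1)+1$ |
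| de Rham, where $m=0$ and $t_k=k$ | (A) | $p\ge n$ |
| The form-valued complexes of [4], including elasticity and divdiv, where $m=1$ and $t_k\le2k$ | (A) | $p\ge2^n+1$ for $n\ge4$; $p\ge10$ for $n=3$ |
| The BGG complex starting with $\nabla^{s+1}$ on scalars, $s\ge1$, where $m=s$ and $t_k\le s+k$ | (A) | $p\ge2^ns+1$ for $n\ge3$ |

The second row recovers the classical spaces $\mathcal P_{p-i}\Lambda^i$. Larger values of $r_c$ give smooth de Rham and Stokes complexes in every dimension. In the last row, conformity forces the first space to be $C^s$, so the degree is optimal by Theorem C. The case $s=1$ is the Hessian complex.

## 3. Two algebraic lemmas

A *quasi-isomorphism* is a map of complexes that induces an isomorphism on cohomology. Give $x^\alpha e$, with $e\in E_j$, the *total degree* $|\alpha|+j$. The operator $D$ preserves total degree.

**Lemma 1.** *For a $\mathbb C$-elliptic graded complex in $c\ge1$ variables, the polynomial complex is exact in each total degree $w>d-c$.*

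*Proof.* The transposed symbol makes the bundles $\bigoplus_j\mathcal O(w-j)\otimes(E^i_j)^*$ an exact sequence on $\mathbb{CP}^{c-1}$. Since $w-j>-c$, none of them has higher cohomology. Their global sections therefore form an exact sequence. Under the pairing $(f,u)\mapsto f(\partial)u(0)$, this sequence is dual to the complexified polynomial complex in total degree $w$. ∎

In particular, $\mathcal P\hookrightarrow\mathbb R[x]\otimes E$ is a quasi-isomorphism.

**Lemma 2.** *Let $\mathcal F$ be a module over $R=\mathbb R[\partial_1,\dots,\partial_n]$ whose de Rham complex $\mathcal F\otimes\Lambda^\bullet$ is exact at every index. Then $\mathcal F\otimes E$ is exact.*

*Proof.* The complex $C=R\otimes E$ is bounded, graded and free. By $\mathbb C$-ellipticity and Nakayama's lemma, its cohomology modules are supported at the origin. They therefore have finite filtrations with quotients $\mathbb R=R/(\partial_1,\dots,\partial_n)$.

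By the Koszul resolution, the hypothesis says that $\operatorname{Tor}^R_*(\mathcal F,\mathbb R)=0$. Hence $\operatorname{Tor}^R_*(\mathcal F,H^i(C))=0$ for all $i$. The Künneth spectral sequence shows that $\mathcal F\otimes_RC$ is exact. ∎

Let $O\subset\mathbb R^n$ be open and contractible. Lemma 2 applies to $\mathcal D'(O)/\mathbb R[x]$ by the de Rham theorem. It applies to $\mathcal D(O)^*/\mathbb R[x]$, where the star is the algebraic dual, by Poincaré duality. With $D^*$ the formal adjoint, we obtain:
$$
\mathcal P\to\mathcal D'(O)\otimes E\ \text{ is a quasi-isomorphism;}\tag{3}
$$
$$
\{z\in\mathcal D(O;E):z\perp\mathcal P\}\ \text{ is exact under }D^*.\tag{4}
$$
For (4), note that the algebraic dual of that complex is $(\mathcal D(O)^*\otimes E)/\mathcal P$.

## 4. Local structure

### Conformity

Each $J_F$ is a subcomplex. Under (G) this follows by counting derivatives. Under (A), $J_F$ consists of the fields whose pullback under the dilation by $\varepsilon$ normal to $F$ is $O(\varepsilon^{r_F+1})$, and this pullback commutes with $D$.

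For a facet $F$, let $1_+$ be the indicator of a half-space bounded by its hyperplane. Put
$$J_F'=\{u\in\mathcal P:D(1_+u)=1_+Du\}.$$
This is a subcomplex because $D^2=0$.

**Lemma 3.** *For facets, $J_F\subset J_F'$. If the jumps of a piecewise $\mathcal P$ field $u$ lie in $J'_F$ on facets and in $J_F$ on smaller faces, then its distributional derivative $Du$ equals its cellwise derivative.*

*Proof.* Let $S$ be the difference of the two derivatives. Suppose that, near a relative interior point of a face $F$ of codimension $c$, $S$ is supported in $F$ and the jumps lie in $J_F$. We show that $S$ vanishes there. Subtracting one polynomial, we may assume that all pieces around $F$ lie in $J_F$.

All weights at $F$ are at most $c(m+1)\le r_c+c$. A term of $D$ with $l$ normal derivatives raises weight by at least $l$. So at most $r_c+c-w$ normal derivatives act on a component of weight $w$. That component of $u$ is $O(\varepsilon^{r_c+1-w})$ within distance $\varepsilon$ of $F$.

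Let $\chi_\varepsilon$ be a cutoff in the normal variables at scale $\varepsilon$, equal to one near $F$. Its support has local volume $O(\varepsilon^c)$. For a test function $\phi$, we get
$$
\langle S,\phi\rangle=\langle S,\chi_\varepsilon\phi\rangle=\int u\cdot D^*(\chi_\varepsilon\phi)+O(\varepsilon)=O(\varepsilon).
$$
The case $c=1$ gives the first assertion. Induction on $c$ gives the second. ∎

Thus $W$ is obtained from the definition of $V$ by replacing $J_F$ with $J_F'$ on facets, and both are subcomplexes. We treat them together, making this replacement for $W$. Set $J_T=0$ for cells, and define
$$
Z_F=\bigcap_{G\subseteq F}J_G,\qquad Z_{\partial F}=\bigcap_{G\subsetneq F}J_G,\qquad\Lambda_F=Z_F^\perp\subset\mathcal P^* .
$$

### A basis adapted to all faces

Fix a cell $T$ with barycentric coordinates $\lambda_a$, indexed by its vertices. Identify faces with their vertex sets, and put $\alpha(G)=\sum_{a\in G}\alpha_a$. Every $u\in\mathcal P$ has a unique expansion $\sum_\alpha\lambda^\alpha u_\alpha$ with $u_\alpha\in E_{p-|\alpha|}$.

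A scalar polynomial has vanishing derivatives through order $s$ on $G$ exactly when its Bernstein coefficients with $\alpha(T\setminus G)\le s$ vanish. Applying this to each weight component gives
$$
u\in J_G\iff u_\alpha\in E_G^{>r_G-\alpha(T\setminus G)}\ \text{ for all }\alpha .\tag{5}
$$

Call a proper face $G$ *near* a multi-index $\alpha$ if
$$\alpha(T\setminus G)\le r_G\quad\text{and}\quad\alpha(G)>r_n .$$
Only near faces impose a condition on $u_\alpha$ in (5). Indeed, the weights in $E_j$ are at least $\max(0,j-t_{\dim G})$. A nontrivial condition therefore forces $\alpha(T\setminus G)\le r_G$ and $\alpha(G)\ge p-r_G-t_{\dim G}>r_n$.

**Lemma 4.** *The faces near a given multi-index have a common vertex.*

*Proof.* Suppose $H$ is a nonempty proper face with $\alpha(T\setminus H)\le r_H$, and $G$ is near $\alpha$. Then $G\cap H\ne\emptyset$, since $\alpha(G)>r_H$. If neither face contains the other, then (2) gives
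$$\alpha(T\setminus(G\cap H))\le r_G+r_H\le r_{G\cap H}.$$
So in every case $G\cap H$ satisfies the hypothesis made on $H$. Now intersect the near faces one at a time. ∎

Fix a vertex $v$. Under (A), the covectors $d\lambda_a$ with $a\ne v$ form a basis. Split $E$ by *type* $\gamma$, where $\gamma_a$ counts the factors $d\lambda_a$ and $\gamma_v=0$. Under (G), give every element type $\gamma=0$.

If $e\in E_{p-|\alpha|}$ has type $\gamma$ and $v\in G$, then $e$ has weight $p-|\alpha|-\gamma(G)$ at $G$. For $e\ne0$, (5) becomes
$$
\lambda^\alpha e\in J_G\iff\operatorname{ord}_G(\lambda^\alpha e):=p-\alpha(G)-\gamma(G)>r_G .\tag{6}
$$
Since $|\alpha|+|\gamma|\le p$, we have $\operatorname{ord}_{G\cap H}\le\operatorname{ord}_G+\operatorname{ord}_H$.

**Lemma 5.** *For each face $G$, choose a complement $\Sigma_G$ of $\sum_{H\subsetneq G}\Lambda_H$ in $\Lambda_G$, separately at each index $i$. Then*
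$$\Lambda_F=\bigoplus_{G\subseteq F}\Sigma_G\qquad\text{for every face }F.$$

*Proof.* Consider $V$ first. For each $\alpha$, choose a vertex common to its near faces. Then choose a basis of $E^i_{p-|\alpha|}$ whose elements have a definite type at that vertex. The products $b=\lambda^\alpha e$ form a basis of $\mathcal P^i$. By (5) and (6), every $J_G$ is spanned by a subset of this basis.

Fix $b$. By subadditivity of $\operatorname{ord}$ and the doubling condition in (2), the faces $G$ with $b\notin J_G$ are closed under intersection. They include $T$, so there is a smallest one, $F(b)$. Hence $\Lambda_F$ is spanned by the dual basis vectors $b^*$ with $F(b)\subseteq F$.

It follows that $\dim\Sigma_G=\#\{b:F(b)=G\}$. The spaces $\Sigma_G$ with $G\subseteq F$ span $\Lambda_F$ by induction, and their dimensions add up. So the sum is direct.

Passing to $W$ changes nothing in codimension at least two, and shrinks $\Lambda_F$ on facets. A complement for $W$ on a facet extends to a complement for $V$. The sum over proper faces therefore remains direct, and $\Sigma_T$ complements it by definition. ∎

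Since $\Lambda_T=\mathcal P^*$, bases of the $\Sigma_G$ are unisolvent degrees of freedom. They are single-valued exactly when the field belongs to $V$. This proves Theorem B(1).

### Exactness of the trace kernels

**Lemma 6.** *Every complex $Z_F$ is exact. Its dimensions do not depend on the shape of $T$.*

*Proof.* Let $F$ be a proper face of codimension $c$. Write $\alpha=(\sigma,\theta)$, where $\sigma$ is indexed by $F$ and $\theta$ by $T\setminus F$. On Bernstein expansions the gradient acts as $\sum_ad\lambda_a\,\partial/\partial\lambda_a$. Thus
$$
D=D_\perp+(\text{terms lowering }|\sigma|),\qquad D_\perp=D\Big(\sum_{a\notin F}d\lambda_a\frac{\partial}{\partial\lambda_a}\Big).
$$
Filter by $|\sigma|$. It suffices to prove that the associated graded complex of $Z_F$, formed by the terms with largest $|\sigma|$, is exact under $D_\perp$.

Fix $\sigma$. A face $G\subseteq F$ near some $(\sigma,\theta)$ is also near $(\sigma,0)$. By Lemma 4, all these faces contain a common vertex $v\in F$. Use types at $v$, and split $E=\bigoplus_\tau E[\tau]$ according to $\tau=\gamma|_F$.

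Under (A), equivariance under diagonal matrices shows that the coefficient of $\eta^\kappa$ in $D(\sum_{a\ne v}\eta_ad\lambda_a)$ adds $\kappa$ to the type. Under either rule, then, $D_\perp$ preserves the *block*
$$C_{\sigma,\tau}=\operatorname{span}\{\lambda^\sigma\lambda^\theta e:\ e\in E[\tau]\cap E_{p-|\sigma|-|\theta|}\}.$$
For $v\in G\subseteq F$, the number $\operatorname{ord}_G=p-\sigma(G)-\tau(G)$ is constant on this block. The other subfaces of $F$ impose no condition on it. Hence $Z_{\partial F}$ is a direct sum of blocks.

*The spaces $V$.* Here $Z_F$ is a direct sum of blocks with $\operatorname{ord}_F>r_c$. We show that each such block is exact.

Under (G), the block is the part of total degree $p-|\sigma|>r_c\ge d-1$ of a polynomial complex in $c$ variables. Its symbol is the restriction of $D(\zeta)$ to the conormal space of $F$, so it is $\mathbb C$-elliptic. Lemma 1 applies.

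Under (A), split the block further by $\beta=\theta+\gamma|_{T\setminus F}$, which $D_\perp$ preserves. Since $|\beta|=\operatorname{ord}_F>r_c\ge cm$, some $a\notin F$ has $\beta_a\ge m+1=t_1$. Filter by $\sum_{b\ne a}\theta_b$. The associated graded complex splits into pieces on which all $\theta_b$ and $\gamma_b$ with $b\ne a$ are fixed.

On such a piece, $\theta_a=\beta_a-\gamma_a$ is nonnegative for every $\gamma_a$ occurring in $E$. The map $\lambda^\sigma\lambda^\theta e/\theta_a!\mapsto e$ therefore identifies the piece with a direct summand of the symbol complex $(E,D(d\lambda_a))$. This is exact.

*The spaces $W$.* Only facets remain. Let $a$ be the vertex opposite $F$, and put $y=\lambda_a$, $\nu=dy$ and $m_i=d_{i+1}-d_i$. At index $i$, a block of $Z_{\partial F}$ is $y^k\lambda^\sigma E^i[\tau]$ with $k=p-|\sigma|-d_i$. So the block is the exact complex $(E[\tau],D(\nu))$, cut off after the last index with $k\ge0$.

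We claim that the associated graded complex of $Z_F$ is obtained by replacing that last term with its $D(\nu)$-kernel.

- If $k\ge m_i$, then $y^k\lambda^\sigma e\in J_F'$.
- If $k<m_i$ and $u=y^ku_k+O(y^{k+1})$ lies in $J_F'$, then the most singular term of $D(1_+u)$ must vanish. This gives $D(\nu)u_k=0$ on $F$.
- Conversely, suppose $e\in E^i[\tau]$ is nonzero and $D(\nu)e=0$. Write $e=D(\nu)e'$ with $e'\in E^{i-1}[\tau]$. Then $y^{k+m_{i-1}}\lambda^\sigma e'\in Z_F$. Its image under $D$ lies in $Z_F$ and has leading term a nonzero multiple of $y^k\lambda^\sigma e$.

This proves the claim, and the resulting complex is exact.

For $V$, the statement about dimensions follows from the basis in Lemma 5. For $W$, use in addition that the ranks in an exact complex are determined by the dimensions of its terms. ∎

## 5. Cohomology

For a subcomplex $X\subset\mathcal T$, let $V(X)$ consist of the families $u_F\in\mathcal P/Z_F$, $F\in X$, that are compatible under passage to subfaces. Then $V(\mathcal T)=V$. Lemma 5 gives
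$$V(X)\cong\prod_{F\in X}\Sigma_F^*\tag{7}$$
as vector spaces. Restriction maps are therefore onto, and
$$0\to V(X\cup Y)\to V(X)\oplus V(Y)\to V(X\cap Y)\to0$$
is an exact sequence of complexes.

**Lemma 7.** *If $X$ is a union of simplices containing a common vertex, then $\mathcal P\to V(X)$ is a quasi-isomorphism.*

*Proof.* For one simplex this is Lemma 6. Otherwise write $X=X'\cup F$. Both $X'$ and $X'\cap F$ are unions of fewer simplices containing the vertex. Apply induction, the sequence above and the five lemma. ∎

Let $\operatorname{St}G$ be the closed star of a face $G$, and let $U_G$ be the intersection of its open star with $\Omega$. The open star is a contractible manifold with boundary, so its interior $U_G$ is contractible. By Lemma 7 and (3), both maps
$$
\mathcal P\to V(\operatorname{St}G)\to\mathcal D'(U_G)\otimes E\tag{8}
$$
are quasi-isomorphisms.

Sum (8) over all $G$, and add the simplicial coboundary given by alternating sums of restrictions. We obtain three double complexes with quasi-isomorphic total complexes.

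The first total complex is $C^\bullet(\mathcal T)\otimes\mathcal P$. Its cohomology is $H^\bullet(\Omega)\otimes K^\bullet$.

The second double complex resolves $V$. Indeed, by (7), the contribution of $\Sigma_F^*$ to a row is $\Sigma_F^*\otimes C^\bullet(\operatorname{St}F)$, and $\operatorname{St}F$ is contractible.

The third is the Čech resolution of $\mathcal D'(\Omega)\otimes E$ for the cover by the sets $U_v$, with $v$ a vertex. This proves Theorem B(2).

## 6. Local commuting projections

By (7), $V^*=\bigoplus_F\Sigma_F$. Write $D^*\ell=\ell\circ D$, so that $D^*\Lambda_F\subset\Lambda_F$. We construct a linear map $z:V^*\to\mathcal D(\Omega;E)$, preserving the index $i$, such that
$$
\langle u,z(\ell)\rangle=\ell(u)\quad(u\in V),\qquad z(D^*\ell)=D^*z(\ell),\qquad\operatorname{supp}z(\ell)\subset\bigcup_{v\in F}U_v\quad(\ell\in\Sigma_F).\tag{9}
$$
Given this map, define $\Pi$ by $\ell(\Pi u)=\langle u,z(\ell)\rangle$. The three properties in (9) say, respectively, that $\Pi$ is a projection, commutes with $D$, and is local.

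### Normalization

Fix a shape regularity bound, and consider all meshes satisfying it simultaneously. A vertex star has boundedly many cells. Their diameters are comparable, since they are connected through facets.

When working at $F$, move its barycenter to the origin and divide lengths by $h_F=\operatorname{diam}\operatorname{St}F$. Multiply the $E_j$ components of fields by $h_F^j$, and transform test functions dually. This preserves $D$ and the construction. The normalizations at $F$ and at its subfaces differ by uniformly bounded transformations.

In these coordinates, choose $\Sigma_F$ to be the orthogonal complement for a fixed inner product on $\mathcal P^*$, and give it an orthonormal basis. The spaces $Z_F$ and $Z_{\partial F}$ are solution spaces of continuously varying linear systems, and have constant dimension. So they vary continuously with the vertices. By compactness, the decompositions in Lemma 5 and the dual nodal basis functions are uniformly bounded.

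The exact complexes $(V(\operatorname{St}G)/\mathcal P)^*$ also have uniformly bounded primitives. To see this, note that there are finitely many combinatorial types of stars. For each type, the normalized vertex positions and scale ratios lie in a compact set on which every cell is nondegenerate. Lemma 7 holds throughout that set, since its proof does not use that the cells are embedded together. The differentials thus vary continuously with constant rank, and their pseudoinverses are bounded.

Call a family of test functions in the sets $U_G$ *controlled* if, after normalization, their supports stay a fixed distance from $\partial U_G$ and each derivative is uniformly bounded.

A bounded family of functionals on $V(\operatorname{St}G)$ has controlled representatives in $U_G$. Extend each functional to all piecewise $\mathcal P$ fields on the star. On each cell, represent it by a polynomial times a bump function supported in the interior.

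Set
$$\mathcal K_G=\{z\in\mathcal D(U_G;E):z\perp V\}.$$

**Lemma 8.** *Every controlled family of $D^*$-cycles in the complexes $\mathcal K_G$ has a controlled family of primitives in $\mathcal K_G$.*

*Proof.* Let $f$ be piecewise linear on the barycentric subdivision of $\operatorname{St}G$, with value one at barycenters in $U_G$ and zero at the others. After normalization, $f$ is uniformly Lipschitz and comparable to the distance from $\partial U_G$. Every set $O_t=\{f>t\}$ with $0\le t<1$ deformation retracts onto $\{f=1\}$. Since $O_0=U_G$, all these open sets are contractible.

Choose $t\in(0,1/2)$ so that the given cycles $z$ are supported in $\{f\ge2t\}$. Fix a sufficiently fine cubical grid. Let $A$ be the union of the closed cubes meeting $\operatorname{supp}z$, and $A'$ the union of those meeting $O_t$. Then
$$A\subset O_t\subset A'\subset O_{t/2}.$$
Only finitely many pairs $(A,A')$ occur.

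For each pair, (4) shows that $D^*$ maps the Fréchet space
$$\{y\in C^\infty:\ \operatorname{supp}y\subset A',\ \operatorname{supp}D^*y\subset A,\ y\perp\mathcal P\}$$
onto the Fréchet space of smooth cycles supported in $A$ and orthogonal to $\mathcal P$. Bounded subsets of the target are relatively compact. Compact sets lift to compact sets under a continuous linear surjection of Fréchet spaces. Hence $z=D^*y$ with $y$ controlled and $y\perp\mathcal P$.

Since $z\perp V$, the functional $y|_V$ is a cycle in $(V(\operatorname{St}G)/\mathcal P)^*$. Write it as $D^*\ell$ with $\ell$ bounded, and represent $\ell$ by a controlled test function $w$. Then $y-D^*w$ is the required primitive. ∎

### The lifting

For a face $F$, let $\mathcal M(F)$ consist of the families $(z_G)_{G\subseteq F}$ with
$$z_G\in\mathcal D(U_G;E),\qquad z_G|_V\in\Lambda_F .$$
An $E^i$-valued component at $G$ has index $i+\dim G$. The differential is $\mathbf d=\partial+(-1)^{\dim G}D^*$, where $\partial$ is the simplicial boundary combined with extension by zero. If $F'\subseteq F$, then $\mathcal M(F')$ is a subcomplex of $\mathcal M(F)$.

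Restriction to $V$, followed by summation over vertices, gives chain maps
$$
\mathcal M(F)\longrightarrow C_\bullet(F)\otimes\Lambda_F\longrightarrow\Lambda_F .\tag{10}
$$
Call their composite $\epsilon$. The first map is onto, with controlled lifts, and its kernel is $\bigoplus_{G\subseteq F}\mathcal K_G$.

*Controlled cycles in $\ker\epsilon$ have controlled primitives in $\ker\epsilon$.* Indeed, the kernel of the second map in (10) is contracted by coning from a vertex of $F$. Use this contraction on the image of the cycle, lift the result to $\mathcal M(F)$, and subtract its boundary. What remains is a controlled cycle with components in the spaces $\mathcal K_G$.

Its components with largest $\dim G$ are $D^*$-cycles. Remove them by Lemma 8, which changes only components of smaller dimension. After at most $n+1$ such steps, nothing remains.

We now construct elements $s(\ell)\in\mathcal M(F)$, linear in $\ell\in\Lambda_F$, with
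$$\epsilon s(\ell)=\ell,\qquad\mathbf ds(\ell)=s(D^*\ell).$$
Use induction on the index $i$ of $\ell$. Let $\ell$ be a basis element of $\Sigma_F$. Since $D^*\ell\in\bigoplus_{G\subseteq F}\Sigma_G$ has index $i-1$, the element $s(D^*\ell)$ is already defined. It is a controlled cycle in $\mathcal M(F)$, and it is zero when $i=0$.

Choose a controlled $y$ with $\epsilon y=\ell$. Then $s(D^*\ell)-\mathbf dy$ is a controlled cycle in $\ker\epsilon$. It equals $\mathbf dw$ for some controlled $w\in\ker\epsilon$. Put $s(\ell)=y+w$, and extend linearly.

Finally, let $z(\ell)$ be the sum of the vertex components of $s(\ell)$. The simplicial boundary terms cancel in this sum, so (9) holds. The induction has $N+1$ stages, so the normalized functions $z(\ell)$ are uniformly bounded. Together with the bounds for the nodal basis, this proves Theorem B(3).

For part 4, form $\mathcal M(F)$ within the submesh whenever $F$ belongs to it. The inclusions $\mathcal M(F')\subset\mathcal M(F)$ persist, so the same induction applies. For faces of the submesh, $z(\ell)$ is now supported in $\Omega_0$. This completes the proof of Theorem B. ∎

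**Corollary.** *Let the complex be homogeneous and $\mathbb C$-elliptic, and let $\Omega$ be a bounded Lipschitz polyhedron. On shape-regular meshes, $V$ and $W$ satisfy uniform discrete Poincaré inequalities. They give stable, convergent mixed methods for the Hodge Laplacian at every index.*

*Proof.* By the abstract theory in [1, Section 3] and Theorem B(3), it remains to check that the $L^2$ complex has closed ranges.

The Sobolev de Rham complexes of a bounded Lipschitz domain compute its de Rham cohomology; see [18]. So Lemma 2 applies to $\bigoplus_{k\in\mathbb Z}\mathcal D'(\Omega)/H^k(\Omega)$, where derivatives lower $k$ by one. Consequently, an $L^2$ field of the form $D_iu$ with $u$ a distribution also has a potential in $H^{d_{i+1}-d_i}(\Omega)$.

Thus the $L^2$ cohomology injects into the distributional cohomology, which is finite-dimensional by Theorem B(2) and Lemma 1. Finite-dimensional cohomology implies closed ranges. ∎

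## 7. Proof of Theorem A

### Sufficiency

Assume that the ranks are constant. Then the symbol sequence is exact at $E^1,\dots,E^{N-1}$ for every $\zeta\ne0$.

Extend (1) to the left by a finite graded free resolution of $\ker(D_0:R\otimes E^0\to R\otimes E^1)$. Such a resolution exists by Hilbert's syzygy theorem. The cokernel of $D_0$ is locally free away from the origin, because the rank is constant. Its resolution therefore splits locally there. Hence the extended symbol sequence is exact at $E^0$, and at all the new spaces, for $\zeta\ne0$.

Apply the same procedure to the transpose of $D_{N-1}$ to extend to the right. After shifting indices and degrees, we have a $\mathbb C$-elliptic graded complex containing (1) as a segment. Apply Theorem B with rule (G), and keep the spaces and projections of that segment.

### Necessity

Let $D=D_i$, and suppose $D(\zeta_0)$ has less than maximal rank for some $\zeta_0\ne0$. The real solutions of $\zeta_0\cdot x=0$ form a proper subspace. So almost every rotation $\Gamma$ of $\mathbb Z^n$ satisfies
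$$\zeta_0\cdot a\ne0\qquad\text{for all }a\in\Gamma\setminus\{0\}.\tag{11}$$
Fix such a lattice, with orthonormal basis $a_1,\dots,a_n$ and fundamental cube $Q$. Triangulate its cubes periodically. Assume that a finite element calculus exists.

*Step 1: a periodic operator.* Let $\Pi_M$ be the projection at index $i$ on the block $\{\sum s_ka_k:|s_k|<2M\}$. Average its conjugates by the lattice translations with $|s_k|\le M$.

On each fixed cell $T$, for large $M$, these averages are uniformly bounded maps from $L^2(\omega_T)$ to a fixed finite-dimensional space. A diagonal subsequence converges weakly to an operator $P$ on $L^2_{\rm loc}(\mathbb R^n;E^i)$.

The operator $P$ is locally bounded, takes piecewise polynomial values of degree at most $p$, and fixes constants. It commutes with $\Gamma$, because a fixed translation changes only a fraction $O(1/M)$ of the terms in the average. Finally, $Du=0$ on $\mathbb R^n$ implies $DPu=0$. We complexify $P$.

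*Step 2: Bloch fields.* Let $Y$ be the finite-dimensional space of complex $E^i$-valued piecewise polynomials of degree at most $p$ on $Q$. For $z\in(\mathbb C\setminus\{0\})^n$, extend $y\in Y$ to $y_z$ by the rule $y_z(x+a_k)=z_ky_z(x)$.

Let $\mathsf M(z)y$ be the restriction of the distribution $Dy_z$ to a fixed bounded neighborhood of $\overline Q$. Then $\mathsf M(z)$ is a finite matrix of Laurent polynomials. Its kernel consists of those $y$ with $Dy_z=0$.

Put $z(\zeta)=(e^{\zeta\cdot a_k})_k$, and define
$$
A(\zeta)w=P(e^{\zeta\cdot x}w)|_Q,\qquad B(\zeta)y=\int_Qe^{-\zeta\cdot x}y\,dx .
$$
These maps depend continuously on $\zeta$, and $B(0)A(0)$ is the identity. By Step 1, $A(\zeta)$ maps $\ker D(\zeta)$ into $\ker\mathsf M(z(\zeta))$. Taking the mean of the periodic distribution $e^{-\zeta\cdot x}Dy_{z(\zeta)}$ shows that $B(\zeta)$ maps $\ker\mathsf M(z(\zeta))$ into $\ker D(\zeta)$.

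*Step 3: the contradiction.* By (11), the functions $t\mapsto e^{t\zeta_0\cdot a}$, $a\in\Gamma$, are linearly independent. So no nonzero Laurent polynomial vanishes identically along $z(t\zeta_0)$. We can therefore choose $\zeta_1=t\zeta_0\ne0$ such that $B(\zeta_1)A(\zeta_1)$ is invertible and $\mathsf M(z(\zeta_1))$ has maximal rank.

Near $\zeta_1$, the kernels of $\mathsf M(z(\zeta))$ form a vector bundle. Take a basis $w_\mu$ of $\ker D(\zeta_1)$, and extend the vectors $A(\zeta_1)w_\mu$ to continuous sections $y_\mu(\zeta)$ of this bundle. For $\zeta$ near $\zeta_1$, the vectors $B(\zeta)y_\mu(\zeta)$ are independent elements of $\ker D(\zeta)$. Hence, on an open set,
$$\operatorname{rank}D(\zeta)\le\operatorname{rank}D(\zeta_1)=\operatorname{rank}D(\zeta_0).$$
This is impossible, because the maximal rank is attained on a dense set. ∎

This argument uses polynomials only to know that $Y$ is finite-dimensional. It therefore also excludes $\Gamma$-periodic families of macroelements, splines or nonpolynomial shape functions.

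## 8. Proof of Theorem C

Fix $u$, and put $q_T=I_Tu$. The derivatives of $q_T$ through order $r$ on a facet do not depend on the simplex $T$ having that facet. For two simplices on the same side, compare both with one on the opposite side.

Any two $n$-simplices with a common face $G$ are connected by a sequence of exchanges of one vertex outside $G$, by the basis exchange lemma. So $q_T|_{\operatorname{aff}G}$ depends only on $G$. Call it $q_G$. Write $G*a$ for the simplex spanned by $G$ and a point $a\notin\operatorname{aff}G$.

Consider the following property.

> $P(k,\rho)$: For each $k$-simplex $G$ there is a polynomial $Q_G$ on $\mathbb R^n$ such that, for every $a\notin\operatorname{aff}G$, the polynomials $q_{G*a}$ and $Q_G|_{\operatorname{aff}(G*a)}$ have the same derivatives through order $\rho$ on $G$.

We have just shown $P(n-1,r)$. We claim that
$$P(k,\rho)\implies P(k-1,2\rho)\qquad(1\le k\le n-1).$$

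Let $H$ be a $(k-1)$-simplex. Place the origin in $H$, let $L$ be its linear span, and write $a'$ for the projection of $a$ onto $L^\perp$. Note that $\dim L^\perp\ge2$.

Fix $i,j\le\rho$. Let $x\in L$ and $b\in L^\perp$, with $a'$ and $b$ linearly independent. Apply $P(k,\rho)$ to both $H*a$ and $H*b$. Since $a'$ is tangent to the first and $b$ to the second,
$$
\partial_{a'}^i\partial_b^jQ_{H*a}(x)=\partial_{a'}^i\partial_b^jq_{H*a*b}(x)=\partial_{a'}^i\partial_b^jQ_{H*b}(x).
$$
The left side is a homogeneous polynomial of degree $j$ in $b$. Choose nonzero interpolation points $b_\mu\in L^\perp$ for such polynomials, with Lagrange basis $\ell_\mu$. If $a'\neq0$ is parallel to none of these points, evaluating the interpolant at $b=a'$ gives
$$
\partial_{a'}^{i+j}q_{H*a}(x)=\sum_\mu\ell_\mu(a')\,\partial_{a'}^i\partial_{b_\mu}^jQ_{H*b_\mu}(x).\tag{12}
$$

The right side is a polynomial $g_{i+j}(x,a')$, homogeneous of degree $i+j$ in $a'$. Different choices of interpolation points give polynomials that agree on a dense set, and hence everywhere. For any given $a\notin L$, the points can be chosen off the line through $a'$. Thus $\partial_{a'}^lq_{H*a}(x)=g_l(x,a')$ for every $a\notin L$ and every $l\le2\rho$. The polynomial
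$$Q_H(x+y)=\sum_{l=0}^{2\rho}\frac{g_l(x,y)}{l!},\qquad x\in L,\ y\in L^\perp,$$
now establishes $P(k-1,2\rho)$.

By induction, $P(0,\rho)$ holds with $\rho=2^{n-1}r$. Take distinct points $v,w$, and let $u$ equal one near $v$ and zero near $w$. On sufficiently short edges from $v$ we have $q=1$, and on those from $w$ we have $q=0$.

By $P(0,\rho)$, the univariate polynomial $q_{[v,w]}$ takes the values one and zero at its endpoints, and its derivatives of orders $1,\dots,\rho$ vanish at both. Its derivative is therefore nonzero and has at least $2\rho$ zeros, counted with multiplicity. Hence $p\ge2\rho+1=2^nr+1$. ∎

## 9. Scope

The constants in Theorem B are uniform in the mesh size, but we do not claim uniformity in $p$. Optimality of the degree is proved only for the complexes starting with $\nabla^{s+1}$, for $n\ge3$. In three dimensions, the specialized elasticity, divdiv and conformal elements of [6, 8, 9] have lower degrees than our general construction.
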